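\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\Up}{\Upsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[The highest downstream water waves]{The height and the crest of the highest steady downstream water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider periodic gravity waves on a current of favorable constant vorticity $\Up$ over a flat bed. We determine the amplitude of the highest waves within a factor of four, for every vorticity, depth and period. For large $\Up$ it lies between $g/(2\Up^2)$ and $(6-3\sqrt3)g/\Up^2$. We prove that the global bifurcation curve always leads to an extreme wave with a corner of $120^\circ$. We also show that no downstream wave overhangs, and that the symmetric monotone ones have slope less than $45^\circ$.
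\end{abstract}
\maketitle

\section{Introduction}

A wind that blows in the direction in which waves travel sets up a sheared current beneath them. Such a current is called \emph{favorable}, and the waves are called \emph{downstream} waves. The simplest model is a two-dimensional inviscid flow of constant vorticity $\Up>0$ over a flat bed. A favorable current keeps the waves low. We ask how high they can nevertheless become, and what the highest ones look like.

Without vorticity, the wave of greatest height has a stagnation point and a corner of $120^\circ$ at each crest. This is the conjecture of Stokes, proved in \cite{AFT,Pl}. For $\Up>0$, Constantin, Strauss and V\u{a}rv\u{a}ruc\u{a} \cite{CSV1} constructed a global curve $\cK$ of downstream waves, parametrized by $s\in(0,\infty)$, with prescribed period $L=2\pi/k$ and conformal mean depth $h$. The main theorem of their paper \cite{CSV2} states that these waves do not overhang, that their amplitudes are bounded, with a bound of order $\Up^{-1}$ for large $\Up$, and that their crests approach stagnation as $s\to\infty$. The properties of the limiting wave are left there as an open problem.

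Lokharu, Wahl\'en and Weber \cite{LWW} improved the amplitude bound to $2g/\Up^2$, for all unidirectional waves. Haziot and Strauss \cite{HS} gave another proof of decay and also treated weak adverse vorticity. These are upper bounds, and they do not identify the true rate. As for the slope, Strauss and Wheeler \cite{SW} proved a bound of $45^\circ$ along a bifurcating continuum for as long as the relative speed at the trough is less than $g/\Up$. They asked whether this last condition always holds.

V\u{a}rv\u{a}ruc\u{a} \cite{V} showed that a symmetric monotone extreme wave with vorticity has either a corner of $120^\circ$ or a horizontal tangent at its crest. The criteria in \cite{V,VW,DY} that exclude the second possibility require the vorticity to vanish at the surface or to be adverse near it. For $\Up>0$ there is a real obstacle, since a parallel flow can have a flat surface made up of stagnation points. Kozlov and Lokharu \cite{KL} obtained highest waves with an angle of $120^\circ$, under a sign condition on the vorticity, along branches of a different kind, on which the Bernoulli constant is fixed and the period is unknown. For related problems in annular domains, see \cite{MW,W}.

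To state our result, we call a downstream wave a \emph{Stokes wave} if it is symmetric and strictly monotone from crest to trough. Precise definitions are in Section 2. All the waves on $\cK$ are Stokes waves. With $\cS$ the free surface and $Q$ the total head, put
\[
A=\max_{\cS}Y-\min_{\cS}Y,\qquad H=\frac Q{2g}-\min_{\cS}Y .
\]
Thus $A$ is the amplitude, $A<H$ for regular waves, and $A=H$ for extreme waves. Let $c$ be the speed of infinitesimal waves relative to the surface current, that is, the positive root of
\begin{equation}\label{disp}
c^2k\coth(kh)+\Up c=g .
\end{equation}

\begin{theorem}\label{main}
Let $\Up,h,k>0$ be arbitrary, and let $\kappa=6-3\sqrt3=0.803\ldots$

(i) No downstream wave overhangs. The slope of every Stokes wave is less than $45^\circ$.

(ii) Every Stokes wave of period $L=2\pi/k$ and conformal mean depth $h$ satisfies
\[
\frac{c^2}{2g}<H<\frac{2c^2}{g}
\qquad\text{and}\qquad
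\frac{H}{\min\{h,L/(2\sqrt3)\}}+\Up\sqrt{\frac H{\kappa g}}<1 .
\]

(iii) Every downstream wave satisfies $A<\kappa g/\Up^2$. The rate is optimal: if $\Up$ is large enough, depending on $g$, $h$ and $k$, then along $\cK$
\[
\liminf_{s\to\infty}A(s)\ge\frac{g}{2\Up^2}.
\]

(iv) Every sequence $s_j\to\infty$ has a subsequence along which the waves on $\cK$ converge to an extreme wave, whose amplitude lies between $c^2/(2g)$ and $2c^2/g$. Its only stagnation points are its crests. Its profile is $C^1$ between them and has a corner of $120^\circ$ at each of them.
\end{theorem}

The upper bound in (iii) extends to non-periodic waves (Theorem \ref{general}). The proof of the lower bound in (iii) shows that the trough condition of \cite{SW} does fail on $\cK$ when $\Up$ is large. We have not found the best constants. In particular, the best constant in the first assertion of (iii) is only shown to lie in $[1/2,\kappa]$.

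Section 2 contains the equations and some identities. In Section 3 we exclude overhanging profiles, without any continuation argument. The upper bounds are proved in Section 4. They are used in Section 5 to bound the slope, and the slope estimate in turn yields the lower bounds of Section 6. In Section 7 we study the limiting waves and complete the proof of Theorem \ref{main}. Section 8 interprets the results physically, and the Appendix contains an inequality for the Hilbert transform.

\section{Preliminaries}

In a frame moving with the wave, the fluid occupies a domain $\Omega$ between the bed $\cB=\{Y=0\}$ and a curve $\cS\subset\{Y>0\}$ without self-intersections. The velocity is $(\psi_Y,-\psi_X)$, where
\begin{equation}\label{eq}
\begin{aligned}
&\Delta\psi=\Up\ \text{ in }\Omega,\qquad \psi=-m\ \text{ on }\cB,\\
&\psi=0\ \text{ and }\ |\nabla\psi|^2+2gY=Q\ \text{ on }\cS .
\end{aligned}
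\end{equation}
Throughout, $\Up>0$ and $n$ is the outer unit normal. A \emph{downstream wave} is a smooth solution of \eqref{eq}, $L$-periodic in $X$, with $\partial_n\psi<0$ on $\cS$. Nothing else is assumed about the shape of $\cS$ or about interior stagnation points. It is a \emph{Stokes wave} if $\cS$ is the graph of an even function $\eta$ with $\eta'<0$ on $(0,L/2)$. We write
\[
d=\min_{\cS}Y,\qquad t=Y-d,\qquad q=|\nabla\psi|,
\]
and denote by $q_0$ and $q_1$ the values of $q$ at the highest and lowest points of $\cS$. Then
\begin{equation}\label{bern}
q^2=q_1^2-2gt\ \text{ on }\cS,\qquad q_1^2=2gH,\qquad q_1^2-q_0^2=2gA .
\end{equation}

Let $[\,\cdot\,]$ denote the mean over a period. Let $\cC_\delta$ be the periodic Hilbert transform for a strip of height $\delta$, which maps $\cos jx$ to $\coth(j\delta)\sin jx$ and $\sin jx$ to $-\coth(j\delta)\cos jx$. If $\Omega$ has conformal mean depth $h$, then $\cS$ has a parametrization $(x/k+\cC_{kh}(v-h),v)$, where $v$ is $2\pi$-periodic and $[v]=h$; see \cite{CSV1}. For a Stokes wave it follows that
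\begin{equation}\label{depth}
d<h<d+A,\qquad [\eta]=h+k\,[v\,\cC_{kh}v']\ge h .
\end{equation}
We need only the following facts about the curve $\cK$, which is called $\cK_-$ in \cite{CSV1,CSV2}.

\begin{theorem}[\cite{CSV1,CSV2}]\label{csv}
For all $\Up,h,k>0$, the curve $\cK$ consists of Stokes waves of period $2\pi/k$ and conformal mean depth $h$, and $q_0\to0$ as $s\to\infty$.
\end{theorem}

Put $u=-\psi_Y$ and $w=-\psi_X$. These functions are harmonic, $w=0$ on $\cB$, and
\begin{equation}\label{cr}
u_X=w_Y,\qquad u_Y=-w_X-\Up .
\end{equation}
On $\cS$ we have $(w,u)=qn$, and we write $u=q\cos\theta$, $w=q\sin\theta$. The operators
\[
\cD=u\partial_X-w\partial_Y,\qquad \cN=w\partial_X+u\partial_Y
\]
equal $q\partial_\sigma$ and $q\partial_n$ on $\cS$, where $\sigma$ is arclength. The pressure
\[
P=\tfrac12(Q-q^2)-gY+\Up\psi
\]
has gradient $(-\cD u,\cD w-g)$ and vanishes on $\cS$. Hence $\nabla P=-p\,(w,u)$ on $\cS$ for some function $p$. Together with \eqref{cr}, this gives on $\cS$
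\begin{equation}\label{surf}
\cD u=pw,\quad \cD w=g-pu,\quad \cN u=pu-g-\Up u,\quad \cN w=(p-\Up)w .
\end{equation}

By \eqref{cr}, for any real constant $a$ the function
\begin{equation}\label{G}
G=u-U+iw,\qquad\text{where } U=a-\Up t,
\end{equation}
is holomorphic in $z=X+iY$ and real on $\cB$. Along $\cS$ we have $dz=e^{-i\theta}d\sigma$, so that
\begin{equation}\label{forms}
G\,dz=q\,d\sigma-U\,dz,\qquad G^2dz=q^2\,d\bar z-2qU\,d\sigma+U^2dz .
\end{equation}

For a Stokes wave, let $\Omega^+$ and $\cS^+$ be the parts of $\Omega$ and $\cS$ where $0<X<L/2$, with $\cS^+$ oriented from crest to trough. Then $w>0$ on $\cS^+$, and $w=0$ on the three straight sides of $\Omega^+$. By the maximum principle,
\begin{equation}\label{wpos}
w>0\quad\text{in }\Omega^+\cup\cS^+ .
\end{equation}

\section{No downstream wave overhangs}

For the waves on $\cK$ the next result was proved in \cite{CSV2} by continuation along the curve. Our proof applies to each wave separately.

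\begin{theorem}\label{graph}
Every downstream wave satisfies $u>0$ in $\overline\Omega$, $P>0$ in $\Omega$ and $p>0$ on $\cS$. In particular, $\cS$ is the graph of a smooth function $\eta$, and $\eta'=-w/u$.
\end{theorem}

We use a familiar maximum principle for the pressure; compare \cite{Sp,V,SW,CSV2}.

\begin{lemma}\label{press}
If $g+\Up u>0$ in $\overline\Omega$, then $P>0$ in $\Omega$ and $p>0$ on $\cS$.
\end{lemma}

\begin{proof}
Let $M$ be the Hessian of $\psi$ and let $e=(0,1)$. Then $\Delta P=2\det M$ and $(M-\Up)\nabla\psi=-\nabla P-ge$. Since $M(M-\Up)=-(\det M)I$, we obtain
\[
\tfrac12q^2\Delta P=-g(g+\Up u)+\nabla P\cdot(\Up\nabla\psi-\nabla P-2ge).
\]
So $P$ has no interior local minimum. It has none on $\cB$, where $P_Y=-g$. Thus $P>0$ in $\Omega$. Since $q>0$ near $\cS$, the Hopf lemma gives $p>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{graph}]
By Lemma \ref{press} it suffices to show that $u>0$. Since $u_Y=-\Up<0$ on $\cB$, the harmonic function $u$ attains its minimum at a point $Z=(X_0,Y_0)$ of $\cS$. There $\cD u=0$ and $\cN u<0$, that is,
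\[
pw=0,\qquad pu<g+\Up u\qquad\text{at }Z .
\]
Suppose that $u(Z)\le0$. Then $p(Z)>0$. Indeed, if $g+\Up u(Z)>0$ this follows from Lemma \ref{press}, and otherwise it follows from $pu<0$. Hence $w=0$, $u=-q$ and $n=(0,-1)$ at $Z$. Moreover $\cD Y=-w=0$ and $\cD^2Y=-g-pq<0$ there. So near $Z$ the surface is a strictly concave graph with its top at $Z$, and the fluid lies above it.

No point of $\cS$ lower than $Z$ has normal $(0,-1)$, because at such a point \eqref{bern} would give $u=-q<u(Z)$. We show that this is topologically impossible.

Take a short arc $\Gamma\subset\cS$ around $Z$ whose endpoints have the same height $Y_1$, and fix $Y_2\in(Y_1,Y_0)$. Regard $\overline\Omega\cap\{Y<Y_2\}$ as a subset of the cylinder $(\R/L\mathbb Z)\times\R$. Each of its components is path connected and has a lowest point. That point is a local minimum of $Y$ on $\overline\Omega$. It cannot lie on $\cS$, where its normal would be $(0,-1)$, so it lies on $\cB$. Back in the plane, the endpoints of $\Gamma$ can therefore be joined to $\cB$, and hence to each other, within $\overline\Omega\cap\{Y<Y_2\}$.

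Together with $\Gamma$ this gives a closed curve in $\overline\Omega$. It meets the upward vertical ray from $(X_0,Y_2)$ exactly once, transversally, so it winds around that point. But $(X_0,Y_2)$ lies in the air region, which is connected, unbounded and disjoint from $\overline\Omega$. This is a contradiction.
\end{proof}

\section{Upper bounds on the amplitudes of the waves}

In this section we take $a=q_1$ in \eqref{G}, so that $G$ vanishes at the trough. By \eqref{bern} and \eqref{forms}, along $\cS$
\begin{equation}\label{cubic}
\im(G^2dz)=(U^2-q^2)\,dt=dE(t),\qquad E(t)=t^2\big(g-\Up q_1+\tfrac13\Up^2t\big).
\end{equation}
This identity expresses the conservation of flow force. A related flow force function was combined with the maximum principle in \cite{KLW}. The use of the Cauchy--Schwarz inequality under the crest is classical for irrotational solitary waves; compare \cite{KP}.

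\begin{theorem}\label{general}
Consider a solution of \eqref{eq}, not necessarily periodic, whose surface is a graph $Y=\eta(X)$ with $\inf\eta>0$. Suppose that $\eta$ and $\psi$ are bounded in $C^2$ and that $\psi_Y<0$ in $\overline\Omega$. Then
\[
\sup\eta-\inf\eta<\kappa g/\Up^2 .
\]
\end{theorem}

\begin{proof}
Put $d=\inf\eta$, $A=\sup\eta-d$ and $q_1=\sqrt{Q-2gd}$. We may assume $A>0$. We claim that $E(A)>0$. If not, then $E\le0$ on $[0,A]$. The function
\[
\Phi=\im\int_0^zG^2dz=\int_0^Y\re G^2(X+iY')\,dY'
\]
is bounded and harmonic, and it vanishes on $\cB$. By \eqref{cubic} there is a constant $\Phi_0$ such that $\Phi=\Phi_0+E(t)\le\Phi_0$ on $\cS$.

If $\Phi_0\le0$, then $\Phi\le0$ in $\Omega$. Hence $G^2=\Phi_Y\le0$ on $\cB$, where $G$ is real. So $G\equiv0$ and the surface is flat, a contradiction.

If $\Phi_0>0$, then $\Psi=\Phi_0Y/d-\Phi$ is nonnegative on $\partial\Omega$, and hence in $\Omega$. Choose points $Z_j\in\cS$ whose heights tend to $d$. Since $\eta''$ is bounded, the slope at $Z_j$ tends to zero, and so $G(Z_j)\to0$. Thus $\Psi(Z_j)\to0$ and $\Psi_Y(Z_j)\to\Phi_0/d>0$. Since $\Psi_{YY}$ is bounded, $\Psi$ is negative somewhere below $Z_j$ for large $j$. This contradiction proves the claim.

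Let $\alpha=\Up^2A/g$. The claim and $q_1^2\ge2gA$ give $\sqrt{2\alpha}<1+\alpha/3$. Equivalently,
\[
\alpha\notin[6-3\sqrt3,\,6+3\sqrt3].
\]
By \cite[Theorem 2.1]{LWW}, every solution of \eqref{eq} with $\eta\in C^1$, $\psi\in C^2(\overline\Omega)$ and $\psi_Y<0$ in $\overline\Omega$ has $\alpha<2$. Hence $\alpha<\kappa$.
\end{proof}

For Stokes waves the inequality $E(A)>0$ can be made quantitative.

\begin{theorem}\label{upper}
Every Stokes wave satisfies
\begin{equation}\label{ub}
\frac H\ell+\frac{\Up q_1}{(3-\sqrt3)g}<1,\qquad\text{where }\ \ell=\min\Big\{d,\frac L{2\sqrt3}\Big\}.
\end{equation}
In particular, $d>h/2$ and $q_1<2c$.
\end{theorem}

The period enters through the following lemma, which is proved in the Appendix.

\begin{lemma}\label{kernel}
Let $W$ be smooth, odd, $2\pi$-periodic and nonnegative on $[0,\pi]$. Then for every $\delta>0$,
\[
2\int_0^\pi\big(\cC_\delta W(\pi)-\cC_\delta W(x)\big)W(x)\,dx\ge\frac{\sqrt3}\pi\Big(\int_0^\pi W\,dx\Big)^2 .
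\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{upper}]
Let $\gamma=-\re G$, so that $\gamma_X=-w_Y$ and $\gamma_Y=w_X$. At the trough $\gamma=0$. By \eqref{wpos}, $\gamma$ is nondecreasing as we go down the side $X=L/2$, back along the bed, and up the side $X=0$. Writing $\gamma_0(Y)=\gamma(0,Y)$ and $\gamma_1(Y)=\gamma(L/2,Y)$, we thus have $0\le\gamma_1\le\gamma_0$ on $[0,d]$. At the crest we find $q_1-\Up A-q_0\ge0$. By \eqref{bern} this means $\Up(q_0+q_1)\le2g$, so that
\begin{equation}\label{two}
\omega_1:=\Up q_1/g<2 .
\end{equation}

Apply Cauchy's theorem to $G$ and $G^2$ in $\Omega^+$ and take imaginary parts. By \eqref{forms} and \eqref{cubic},
\[
A\big(q_1-\tfrac12\Up A\big)=M_1+M_2,\qquad E(A)=E_1+E_2,
\]
where
\begin{align*}
M_1&=\int_0^d(\gamma_0-\gamma_1)\,dY,& M_2&=\int_d^{d+A}\gamma_0\,dY,\\
E_1&=\int_0^d(\gamma_0^2-\gamma_1^2)\,dY,& E_2&=\int_d^{d+A}\gamma_0^2\,dY .
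\end{align*}
Since $G$ is not constant, the Cauchy--Schwarz inequality gives $E_2>M_2^2/A$. Since $\gamma_0^2-\gamma_1^2\ge(\gamma_0-\gamma_1)^2$, it also gives $E_1\ge M_1^2/d$.

Next, Cauchy's theorem in the rectangle $(0,L/2)\times(0,d)$ yields
\[
M_1=\int_0^{L/2}w(X,d)\,dX,\qquad E_1=2\int_0^{L/2}(\gamma w)(X,d)\,dX .
\]
Let $W(x)=w(x/k,d)$. Expanding $G$ in a Fourier series in the strip $0<Y<d$, we see that $\gamma(x/k,d)=\cC_{kd}W(\pi)-\cC_{kd}W(x)$. Lemma \ref{kernel} now gives $E_1\ge2\sqrt3\,M_1^2/L$. Altogether,
\[
E(A)>\frac{M_1^2}\ell+\frac{M_2^2}A\ge\frac{(M_1+M_2)^2}{\ell+A},
\]
which simplifies to
\[
q_1^2<gA+\tfrac1{12}\Up^2A^2+\ell\big(g-\Up q_1+\tfrac13\Up^2A\big).
\]
The right side increases with $A$, so we may replace $A$ by $H$. Since $q_1^2=2gH$ and $\Up^2H=g\omega_1^2/2$, we get
\[
\frac H\ell\Big(1-\frac{\omega_1^2}{24}\Big)<1-\omega_1+\frac{\omega_1^2}6
=\Big(1-\frac{\omega_1}{3-\sqrt3}\Big)\Big(1-\frac{\omega_1}{3+\sqrt3}\Big).
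\]
By \eqref{two} the last factor is positive and at most $1-\omega_1^2/24$. This proves \eqref{ub}.

In particular $H<d$, so $h<d+H<2d$ by \eqref{depth}. Finally, $\min\{x,\pi/\sqrt3\}\le2\tanh x$ for $x>0$, because $\tanh$ is increasing and concave and the inequality holds at $x=\pi/\sqrt3$. Hence $\ell\le2\tanh(kh)/k$, and \eqref{ub} implies
\[
(q_1/2)^2k\coth(kh)+\Up q_1/2<g .
\]
Comparison with \eqref{disp} gives $q_1<2c$.
\end{proof}

\section{Bound on the slopes of the waves}

As in \cite{SW}, which builds on \cite{Am}, we show that $u^2-w^2$ increases from crest to trough. In \cite{SW} this is deduced from the inequality $w_Y\ge0$, whose proof requires the trough condition. We use a weaker inequality which, thanks to Theorem \ref{upper}, always holds.

\begin{theorem}\label{slope}
Every Stokes wave satisfies, on $\cS^+$,
\begin{equation}\label{sl}
0<\theta<\frac\pi4,\qquad pu\ge\frac g2,\qquad q^2\tan\frac\theta2\le gX .
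\end{equation}
\end{theorem}

\begin{lemma}\label{key}
The harmonic function $f=w_Y+\dfrac{\Up^2}{6g}\,w$ is nonnegative in $\overline{\Omega^+}$.
\end{lemma}

\begin{proof}
On the vertical sides $f=0$, and on the bed $f=w_Y\ge0$. Suppose that $f$ has a negative minimum. It is attained at a point $Z\in\cS^+$, where $\cD f=0$ and $\cN f\le0$. Thus
\begin{equation}\label{Lneg}
\cL f(Z)\le0,\qquad\text{where }\ \cL=2uw\,\cN-(u^2-w^2)\,\cD .
\end{equation}

We compute $\cL f$ on $\cS$. By \eqref{cr}, the relation $u\cD u+w\cD w=gw$ reads
\[
(u^2-w^2)w_Y+2uw\,w_X+\Up uw=gw .
\]
Apply $\cD$, and use $\cD w_X=-\cN w_Y$ and then \eqref{surf}:
\begin{align*}
\cL w_Y&=(2\cN w+\Up w)\,\cD u+(2\cD w+\Up u-g)\,\cD w\\
&=p(2p-\Up)q^2-gu(3p-\Up)+g^2 .
\end{align*}
Also by \eqref{surf},
\begin{gather}
\cL w=puq^2-2\Up uw^2-g(u^2-w^2),\notag\\
q^2w_Y=u\,\cN w-w\,\cD w=w\,(2pu-g-\Up u).\label{wY}
\end{gather}
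Introduce the dimensionless quantities
\[
\omega=\frac{\Up q}g,\quad \mu=\frac{\omega^2}6,\quad
\xi=\frac{2pq}g-\omega-(1-\mu)\cos\theta,\quad b=(1+\mu)\cos\theta-\omega .
\]
The preceding formulas become
\begin{align}
q^2f&=gw\,\big(\xi\cos\theta-(1-\mu)\sin^2\theta\big),\label{f1}\\
g^{-2}\cL f&=\tfrac12\xi(\xi-b)+(1+\mu-2\mu\omega\cos\theta)\sin^2\theta .\label{f2}
\end{align}
Here $0<\theta<\pi/2$. By Theorem \ref{upper}, $0<\omega<3-\sqrt3<4/3$. Hence $\omega<1+\mu$, $\mu<8/27$ and $\mu(2\omega-1)<1/2$. So the coefficient of $\sin^2\theta$ in \eqref{f2} exceeds $1/2$. To contradict \eqref{Lneg} it is therefore enough to show that $\xi(\xi-b)\ge-\sin^2\theta$ at $Z$.

If $b\le0$, then $|b|\le(1+\mu)(1-\cos\theta)\le2\sin\theta$, and $\xi(\xi-b)\ge-b^2/4\ge-\sin^2\theta$. If $b>0$ and $\xi\le0$, there is nothing to prove. If $b>0$ and $\xi>0$, then $f(Z)<0$ and \eqref{f1} give
\[
\xi b\le(1+\mu)\,\xi\cos\theta<(1-\mu^2)\sin^2\theta .
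\]
This covers all cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slope}]
Lemma \ref{key}, \eqref{wY} and $\Up q<4g/3$ give on $\cS^+$
\[
2pu-g\ge\Up\Big(u-\frac{\Up q^2}{6g}\Big)\ge\Up\Big(u-\frac q4\Big).
\]
The right side is positive wherever $w\le u$. By \eqref{surf}, $\cD(u^2-w^2)=2w(2pu-g)$. So $u^2-w^2$, which is positive at the crest, increases for as long as it is nonnegative. It therefore stays positive, and the first two assertions follow.

Again by \eqref{surf},
\begin{equation}\label{curv}
\cD(q^2)=2gw,\qquad q^2\cD\theta=gu-pq^2 .
\end{equation}
Consequently
\[
\cD\Big(gX-q^2\tan\frac\theta2\Big)=\frac{q\,(pq+g-3g\sin^2\theta)}{1+\cos\theta}>0,
\]
since $pq\ge g/2$ and $\sin^2\theta<1/2$. Integration from the crest gives the last assertion.
\end{proof}

\section{Lower bounds on the heights of the waves}

\begin{theorem}\label{lower}
(a) Every Stokes wave satisfies $q_1>c$.

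(b) Given $g$, $h$ and $k$, there is $\Up_0$ such that, for $\Up>\Up_0$, every Stokes wave with $q_0\le c/2$ satisfies $q_1>g/\Up$.
\end{theorem}

Both parts follow from one integral inequality. It is obtained by testing against $\sin kz$, in the spirit of the nonlocal formulation of \cite{AFM}. We parametrize $\cS^+$ by $t\in(0,A)$ and put $R=q+\Up t$.

\begin{lemma}\label{test}
Every Stokes wave satisfies
\[
\int_0^AB\,\cosh kY\,\sin kX\,dt\ge0,\qquad\text{where }\ B=kqR-(g-\Up R)\tanh kY .
\]
\end{lemma}

\begin{proof}
Take $a=0$ in \eqref{G}, so that $U=-\Up t$ and $R=q-U$. The form $G^2\sin kz\,dz$ is real on the three straight sides of $\Omega^+$, so its integral over $\cS^+$ is real. By \eqref{forms},
\[
G^2dz=R^2dX+2\Up tq\,(d\sigma-dX)+i(U^2-q^2)\,dY,
\]
and $d\sigma-dX=\tan(\theta/2)\,|dt|$. Therefore
\begin{align*}
0={}&\int_0^A(q^2-U^2)\cosh kY\sin kX\,dt+\int_0^{L/2}R^2\sinh kY\cos kX\,dX\\
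&+2\Up\int_0^Atq\tan\frac\theta2\,\sinh kY\cos kX\,dt .
\end{align*}
Since $dR/dt=\Up-g/q$, an integration by parts turns the second integral into
\[
\int_0^A\Big(R^2\cosh kY+\frac{2R}k\Big(\Up-\frac gq\Big)\sinh kY\Big)\sin kX\,dt .
\]
In the third we use $kq\tan(\theta/2)\cos kX\le(g/q)\sin kX$, which follows from \eqref{sl} and from $x\cos x\le\sin x$ on $[0,\pi]$. Since $q^2-U^2+R^2=2qR$, we obtain
\[
0\le\int_0^A\Big(kqR\cosh kY+\Big(\Up R-\frac{g(R-\Up t)}q\Big)\sinh kY\Big)\sin kX\,dt .
\]
As $R-\Up t=q$, this is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Put $T=\tanh kh$. By \eqref{bern}, on $\cS^+$
\begin{equation}\label{conc}
q<q_1-gt/q_1,\qquad\text{and hence}\qquad R\le q_1\ \text{ if }\ \Up q_1\le g .
\end{equation}

(a) Suppose that $q_1\le c$. Then $g-\Up q_1\ge kq_1^2/T$ by \eqref{disp}. So \eqref{conc} gives $R\le q_1$ and $q<q_1(1-kt/T)$, and therefore
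\[
B\le kqq_1-(g-\Up q_1)\tanh kY<\frac{kq_1^2}T\,(T-kt-\tanh kY).
\]
Let $\tau=[\eta]-d\in(0,A)$ be the mean of $t$ with respect to $X$. By \eqref{depth},
\[
T-\tanh kY\le k(h-Y)_+\le k(\tau-t)_+ .
\]
Thus $B<-k^2q_1^2\chi(t)/T$, where $\chi(t)=\min\{t,2t-\tau\}$. Lemma \ref{test} gives $\int_0^A\chi\cosh kY\sin kX\,dt<0$. Since $\chi$ has the sign of $t-\tau/2$, we have $\chi\cosh kY\ge\chi\cosh k(d+\tau/2)$. Hence
\begin{equation}\label{J}
J:=\int_0^A\chi(t)\sin kX\,dt<0 .
\end{equation}

We show that in fact $J\ge0$. The primitive of $\chi$ that vanishes at $\tau$ is $(t-\tau)\rho(t)$, where $\rho(t)=\min\{t,(t+\tau)/2\}$ is nonnegative and increasing. So
\[
J=k\int_0^{L/2}(t-\tau)\,\rho(t)\cos kX\,dX .
\]
Let $X_0$ be the point where $t=\tau$. If $kX_0\le\pi/2$, then $\rho(t)\cos kX-\rho(\tau)\cos kX_0$ is nonnegative for $X<X_0$ and nonpositive for $X>X_0$. Hence
\[
J\ge k\rho(\tau)\cos kX_0\int_0^{L/2}(t-\tau)\,dX=0 .
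\]
If $kX_0>\pi/2$, the integrand is nonnegative on $(X_0,L/2)$, while $(0,X_0)$ contributes $\int_\tau^A\chi\sin kX\,dt\ge0$. In both cases \eqref{J} is contradicted.

(b) Choose units of length and time in which $g=\Up=1$. The wave number becomes $\varepsilon=gk/\Up^2$, the number $T$ is unchanged, and $c\to1$ as $\varepsilon\to0$. Suppose that $q_1\le1$. By \eqref{bern} and \eqref{conc} we have $qR\le1$ and
\[
1-R\ge1-q-\tfrac12(1-q^2)=\tfrac12(1-q)^2\ge\tfrac12t^2 .
\]
Since $Y>h/2$ on $\cS$, we also have $\tanh\varepsilon Y\ge T/2$. So $B\le(2\varepsilon/T-t^2/2)\tanh\varepsilon Y$. We insert this in Lemma \ref{test} and remove the increasing weight $\sinh\varepsilon Y$ as before:
\[
\int_0^A\big(t^2-4\varepsilon/T\big)\sin\varepsilon X\,dt\le0 .
\]
The negative part of the integrand contributes $O(\varepsilon^{3/2})$. By (a), $A>3c^2/8>1/3$ for small $\varepsilon$. For $1/9\le t\le2/9$ the slope bound then gives $1/9\le X\le L/2-1/9$, so that $\sin\varepsilon X\ge\sin(\varepsilon/9)$. The positive part thus contributes at least a fixed multiple of $\varepsilon$. This is impossible for small $\varepsilon$.
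\end{proof}

\section{The limiting waves have a corner of $120^\circ$}

\begin{theorem}\label{limit}
Fix $\Up,h,k>0$. Every sequence of Stokes waves with $q_0\to0$ has a subsequence along which $m$, $Q$, $\eta$ and $\nabla\psi(X,y\eta(X))$ converge, uniformly for $X\in\R$ and $0\le y\le1$. The limit is a solution of \eqref{eq} with $\psi\in C^1(\overline\Omega)\cap C^\infty(\Omega)$ and $\eta(0)=Q/(2g)$. Except at the crests, $\psi_Y<0$ in $\overline\Omega$ and $\eta$ is $C^1$. Moreover,
\[
\lim_{X\to0\pm}\eta'(X)=\mp\frac1{\sqrt3}.
\]
\end{theorem}

A horizontal tangent is excluded by the next lemma. It rests on the principle that a positive solution of the linearized problem, here $w$, yields a stability inequality. For such inequalities in free boundary problems, see \cite{CJK}. We write $q(X)$ for $q(X,\eta(X))$.

\begin{lemma}\label{nondeg}
Every Stokes wave satisfies
\[
q(X)^2\ge\min\Big\{\frac{gX}{18\pi},\frac{g^2}{16\Up^2}\Big\}\qquad\text{for }0<X\le\min\{h,L/2\}.
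\]
\end{lemma}

\begin{proof}
Fix $X_1$ in this range with $\Up q(X_1)\le g/4$. Let $Z$ be the point of $\cS$ above $X_1/2$, let $r=X_1/3<d$, and put $\zeta=(1-|z-Z|/r)_+$. By \eqref{wpos}, $w>0$ on $\overline\Omega\cap\operatorname{supp}\zeta$. Since $w$ is harmonic,
\[
\int_{\cS}\zeta^2\,\frac{\partial_nw}w\,d\sigma=\int_\Omega\nabla\Big(\frac{\zeta^2}w\Big)\cdot\nabla w\le\int_\Omega|\nabla\zeta|^2\le\pi .
\]
On $\cS\cap\operatorname{supp}\zeta$ we have $q\le q(X_1)$, so \eqref{surf} and \eqref{sl} give
\[
\frac{\partial_nw}w=\frac{pq-\Up q}{q^2}\ge\frac g{4q(X_1)^2}.
\]
Finally $\int_{\cS}\zeta^2d\sigma\ge2r/3$. Hence $q(X_1)^2\ge gr/(6\pi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
\emph{Step 1: compactness.} By \eqref{depth} and Theorems \ref{upper} and \ref{slope}, we have $h/2<\eta<Q/(2g)<2h$, $q_1<2c$ and $|\eta'|<1$. Take $a=0$ in \eqref{G}. Then $G$ is uniformly bounded on $\cS$, and hence in $\Omega$, by reflection in $\cB$ and the maximum principle. So $\nabla\psi$ and $m$ are bounded. By \eqref{surf}, $u$ increases along $\cS^+$ and $\partial_nw\le\partial_\sigma u$ there. Therefore
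\[
\int_{\Omega^+}|G'|^2=\int_{\cS^+}w\,\partial_nw\,d\sigma\le\int_{\cS^+}w\,du\le q_1^2 .
\]

We deduce equicontinuity by the Courant--Lebesgue argument. Call a quantity small if it tends to zero with $\delta$, uniformly along the sequence and in $Z\in\cS$. By the last estimate and the Cauchy--Schwarz inequality, there is $r\in(\delta,\sqrt\delta)$ such that the oscillation of $G$ on $\Omega\cap\partial B_r(Z)$ is $O(|\log\delta|^{-1/2})$. Since $|\eta'|<1$, this set is a single arc, with the same endpoints as the arc $I=\cS\cap B_r(Z)$. The oscillations of $t$ and $q$ on $I$ are small by \eqref{bern}.

If $I$ contains no crest or trough, then $u$ is monotone on $I$, so its oscillation there is small. Otherwise $I$ contains exactly one such point. Then $w$ has opposite signs at the endpoints, and so is small at both. Thus $u-q$ is small at the endpoints and zero at the crest or trough. Since $u$ is monotone in between, its oscillation is again small. In either case $w^2=q^2-u^2$, and hence the continuous function $w$, has small oscillation on $I$. By the maximum principle, $G$ has small oscillation in $\Omega\cap B_r(Z)$.

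Away from $\cS$, Cauchy's estimates apply. The Arzel\`a--Ascoli theorem now gives the asserted convergence, and the limit solves \eqref{eq} with $\eta(0)=Q/(2g)$. It inherits the monotonicity of $\eta$, the estimate of Lemma \ref{nondeg}, the inequalities $u\ge0$ and $P\ge0$ in $\Omega$, and the inequality $u\ge q/\sqrt2$ on $\cS$. So $u>0$ on $\cS$ away from the crests. There the slopes $-w/u$ converge locally uniformly, and $\eta$ is $C^1$. Also $u>0$ in $\Omega$ by the strong maximum principle, and on $\cB$ because $u_Y=-\Up$ there.

\emph{Step 2: homogeneity.} We use the monotonicity formula of \cite{VW}, written in divergence form. Move the origin to a crest of the limiting wave, regard $z=(X,Y)$ as a vector, and let $r=|z|$. Now $q^2=-2gY$ on $\cS$, and $P\ge0$ reads $q^2\le2g|Y|+2\Up\psi$. Since $\psi\le C|Y|$, we obtain
\begin{equation}\label{growth}
q^2\le C|Y|,\qquad 0\le\psi\le C|Y|^{3/2}\qquad\text{in }\Omega .
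\end{equation}
Put
\[
\Theta=z\cdot\nabla\psi-\tfrac32\psi,\qquad V_0=(q^2-2gY)z-2\Theta\nabla\psi,\qquad V=\frac{V_0}{r^3}-\frac{9\psi^2z}{2r^5}.
\]
Then $\dv V_0=3(q^2-2gY)-2\Up\Theta$ and $\dv(r^{-5}\psi^2z)=2r^{-5}\psi\Theta$. Hence
\[
\dv V=6r^{-5}\Theta^2-2\Up r^{-3}\Theta .
\]
On $\cS$ we have $V\cdot n=0$. By \eqref{growth}, $|V|\le C/r$ and $r^{-3}|\Theta|\le Cr^{-3/2}$. Integrating over $\Omega\cap\{\delta<r<r_0\}$ for a small fixed $r_0$ and letting $\delta\to0$, we find
\begin{equation}\label{weiss}
\int_{\Omega\cap B_{r_0}}r^{-5}\Theta^2<\infty .
\end{equation}

Extend $\psi$ by zero above $\cS$, and let $\psi_\varepsilon(z)=\varepsilon^{-3/2}\psi(\varepsilon z)$ and $\eta_\varepsilon(X)=\eta(\varepsilon X)/\varepsilon$. These functions are locally uniformly Lipschitz. Every sequence $\varepsilon\to0$ thus has a subsequence along which they converge locally uniformly, say to $\psi_0$ and $\eta_0$. The function $\psi_0\ge0$ is harmonic in $\Omega_0=\{Y<\eta_0(X)\}$ and vanishes elsewhere. The integral in \eqref{weiss} is scale invariant, so $z\cdot\nabla\psi_0=\frac32\psi_0$ almost everywhere. That is, $\psi_0$ is homogeneous of degree $3/2$.

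\emph{Step 3: the corner.} As a distribution, $\Delta\psi_\varepsilon$ is at least the measure $|\nabla\psi_\varepsilon|\,d\sigma$ on the graph of $\eta_\varepsilon$. Let $\zeta\ge0$ be a test function equal to $1$ on $B_2$. For small $\varepsilon$, Lemma \ref{nondeg} gives
\[
\int\psi_\varepsilon\,\Delta\zeta\ge\int_{-1}^1\Big(\frac{g|X|}{18\pi}\Big)^{1/2}dX .
\]
Hence $\psi_0\not\equiv0$, and by the strong maximum principle $\Omega_0=\{\psi_0>0\}$. So $\Omega_0$ is a sector. It carries a positive harmonic function of degree $3/2$ that vanishes on its sides, so its opening is $2\pi/3$. By evenness, $\eta_0=-|X|/\sqrt3$. As the sequence was arbitrary,
\begin{equation}\label{secant}
\eta(X)/X\to-1/\sqrt3\qquad\text{as }X\downarrow0 .
\end{equation}

It remains to pass to the derivative. For the approximating waves, \eqref{curv} and Lemma \ref{nondeg} give $d\theta/dX\le g/q^2\le18\pi/X$ on a fixed interval to the right of $0$. So $\theta-18\pi\log X$ is nonincreasing there, and this persists in the limit. Fix $\lambda>1$. By \eqref{secant} and the mean value theorem, there are points $X_-\in(X/\lambda,X)$ and $X_+\in(X,\lambda X)$ with $\theta(X_\pm)\to\pi/6$ as $X\downarrow0$. Moreover,
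\[
\theta(X_+)-18\pi\log\lambda\le\theta(X)\le\theta(X_-)+18\pi\log\lambda .
\]
Letting $X\downarrow0$ and then $\lambda\downarrow1$, we conclude that $\theta(X)\to\pi/6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (i) is contained in Theorems \ref{graph} and \ref{slope}. Part (ii) follows from Theorems \ref{upper} and \ref{lower}(a), because $q_1^2=2gH$, $d<h$ and $(3-\sqrt3)^2=2\kappa$. The upper bound in (iii) follows from Theorems \ref{graph} and \ref{general}. By Theorem \ref{csv}, $H-A=q_0^2/(2g)\to0$ along $\cK$. So Theorem \ref{lower}(b) gives the lower bound in (iii), and Theorem \ref{limit} together with (ii) gives (iv).
\end{proof}

\section{Physical interpretation}

In terms of velocities, Theorem \ref{main}(ii) says that water passes the trough of any Stokes wave at a relative speed between $c$ and $2c$. One of the two terms on the left of \eqref{disp} is at least $g/2$, and so
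\[
\frac14\Lambda\le\frac{c^2}g\le\Lambda,\qquad\text{where }\ \Lambda=\min\Big\{\frac{\tanh kh}k,\frac g{\Up^2}\Big\}.
\]
Up to absolute constants, the height of an extreme wave is therefore the smallest of three lengths: the depth, the wavelength and the shear length $g/\Up^2$. For weak shear this agrees with Miche's approximate breaking criterion \cite{Mi}, in which the limiting height is proportional to $\tanh(kh)/k$.

A strong favorable current makes the highest waves low, but it does not make their slopes small. However large $\Up$ is, slopes arbitrarily close to $30^\circ$ occur on $\cK$, while $45^\circ$ is never reached. Finally, the downward acceleration of a surface particle is $\cD w=g-pu$. By \eqref{sl}, in a Stokes wave it never exceeds $g/2$.

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{kernel}]
Since $\coth(j\delta)=1+2\sum_{l\ge1}e^{-2jl\delta}$, summing the Fourier series gives
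\[
\cC_\delta W(x)=\frac1{2\pi}\,\mathrm{PV}\!\int_{-\pi}^\pi\beta(x-y)W(y)\,dy,\qquad
\beta(x)=\cot\frac x2+2\sum_{l=1}^\infty\phi_l(x),
\]
where $\phi_l(x)=\sin x/(\cosh2l\delta-\cos x)$. As $W$ is odd, we may instead integrate $\beta(x-y)-\beta(x+y)$ against $W$ over $(0,\pi)$. The antisymmetric kernel $\beta(x-y)$ contributes nothing to $\int_0^\pi W\,\cC_\delta W\,dx$. So the left side in the lemma equals
\[
\frac1\pi\int_0^\pi\!\!\int_0^\pi\big(\beta(\pi-x)+\beta(\pi-y)+\beta(x+y)\big)W(x)W(y)\,dx\,dy .
\]
It suffices to show that $\beta(x_1)+\beta(x_2)+\beta(x_3)\ge\sqrt3$ whenever $x_i>0$ and $x_1+x_2+x_3=2\pi$.

The numbers $x_i/2$ are the angles of a triangle, so the sum of their cotangents is at least $\sqrt3$. It remains to check that $\sum_i\phi_l(x_i)\ge0$. This is clear if all $x_i\le\pi$. If, say, $x_3>\pi$, then $x_1+x_2<\pi$ and
\[
-\phi_l(x_3)=\phi_l(x_1+x_2)\le\phi_l(x_1)+\phi_l(x_2),
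\]
because on $[0,\pi]$ the numerator of $\phi_l$ is subadditive and nonnegative, while its denominator is positive and increasing.
\end{proof}

\end{document}
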